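\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{def1}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DG}{\mathcal{D}'_{\Gamma}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\tdyn}{\tau_{\mathrm{dyn}}}
\newcommand{\ttop}{\tau_{\mathrm{top}}}
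\newcommand{\tfil}{\tau_{\mathrm{fil}}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\SDet}{SDet}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Pollicott-Ruelle resonant states and Turaev torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Anosov flow and every flat vector bundle, we prove that the complex of Pollicott--Ruelle resonant states at zero, together with the leading coefficient at zero of the twisted Ruelle zeta function, computes Turaev's refined torsion up to sign. The dimension is arbitrary, and the bundle need not be acyclic or unitary. This proves the modified Fried conjecture of Bismut and Shen, as well as Fried's original formula whenever zero is not a resonance. The same result holds for nonsingular Axiom A flows with strong transversality and, basic set by basic set, for all Axiom A flows without cycles.
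\end{abstract}

\maketitle

\section{Introduction}

Let $\E$ be a flat vector bundle over a closed manifold $M$. A triangulation of $M$, or the gradient flow of a Morse function, produces a finite dimensional complex which computes the cohomology of $M$ with coefficients in $\E$. This complex has a preferred volume element, and Reidemeister discovered that the volume element carries information which the cohomology does not see. The resulting invariant, the torsion, is in general only defined up to sign and up to the determinant of a holonomy of $\E$. Turaev showed that a vector field without zeros removes the second ambiguity~\cite{Tu90}.

Fried asked when the torsion can be recovered from the closed orbits of such a vector field, as the value at zero of a twisted Ruelle zeta function. He proved formulas of this kind for nonsingular Morse-Smale flows~\cite{F87} and for geodesic flows of hyperbolic manifolds~\cite{F86a}, and he conjectured that they persist in variable negative curvature~\cite{F95}. For a general Anosov flow, the zeta function has a meromorphic continuation~\cite{GLP13, DyZw16} whose zeros and poles are Pollicott-Ruelle resonances~\cite{BuLi07, FaSj11}. Zero may be one of these resonances, even if $\E$ is acyclic. Becker and Lawton recently used this phenomenon to disprove the conjecture in its original form~\cite{BeLa26}.

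Dang and Rivi\`ere proved in~\cite{DaRi17} that the resonant states at zero form a finite dimensional complex which computes the twisted De Rham cohomology. Chaubet and Dang~\cite{ChDa24}, and then Bismut and Shen~\cite{BiSh24}, observed that the zeta function endows this complex with a volume element. The purpose of this article is to show that it is the right one. The complex of resonant states thus computes the torsion, exactly as a Morse complex does.

\section{Statement of the main results}

\subsection{Dynamical framework}
Let $M$ be a smooth compact manifold of dimension $n\geq 2$, not necessarily orientable, and let $(\E,\nabla)$ be a flat complex vector bundle over $M$. We allow $M$ to have a boundary, which is useful even for the proof in the closed case. A smooth vector field $V$ is called \emph{nonsingular} if it has no zero and is transverse to $\partial M$. It enters $M$ along $\partial_-M$ and leaves along $\partial_+M$. An orbit of its flow $\varphi^t$ is \emph{complete} if it is defined for all times.

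We write $\Omega$ for the space of smooth $\E$-valued forms vanishing to infinite order on $\partial_-M$, and $d=d^\nabla$. The cohomology of $(\Omega,d)$ is $\HH=\HH^\bullet(M,\partial_-M;\E)$. We set $\Lie=d\iota_V+\iota_Vd$. Then $e^{-t\Lie}$ is the pullback by $\varphi^{-t}$ combined with parallel transport, and it is zero where $\varphi^{-t}$ is not defined.

The flow lifts to $V^\perp=\{\xi\in T^*M:\xi(V)=0\}$ by $\Phi^t=((d\varphi^t)^T)^{-1}$. Our only dynamical assumption is:
\begin{equation}\tag{H}\label{H}
\text{no complete orbit of $\Phi^t$ in $V^\perp\setminus 0$ is bounded.}
\end{equation}
A covector with a bounded orbit annihilates every tangent vector which is contracted in the future or in the past. Hence \eqref{H} holds for Anosov flows, and more generally when the complete orbits form a hyperbolic set. It also holds for nonsingular Axiom A flows with strong transversality, in particular for nonsingular Morse-Smale flows.

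\subsection{Resonant states and dynamical torsion}\label{ss:dyn}
Under \eqref{H}, the resolvent
$$R(z)=\int_0^{+\infty}e^{-tz}e^{-t\Lie}\,dt$$
extends meromorphically to $\IC$ as an operator from $\Omega$ to currents.\footnote{If there is a boundary, we prolong $M$ beyond $\partial_-M$, we remove $\partial_+M$, and we only consider currents supported in $M$.} We denote by $\pi_0$ its residue at $0$. The range $C=C^\bullet_{V,\nabla}(0)$ of $\pi_0$ is the finite dimensional space of \emph{resonant states} at $0$. It is preserved by $d$ and by $\iota_V$, and $(C,\iota_V)$ is exact. The zeta function
$$Z_{V,\nabla}(z)=\prod_{\gamma}\det\left(1-\varepsilon_\gamma e^{-z\mathcal{P}_\gamma}M_\gamma\right)^{(-1)^{s_\gamma}}$$
extends meromorphically as well. Here $\gamma$ runs over the primitive closed orbits, $\mathcal P_\gamma$ is the period and $M_\gamma$ is the parallel transport in $\E$ along $\gamma$. The stable bundle of $\gamma$ has rank $s_\gamma$, and $\varepsilon_\gamma$ is $1$ if it is orientable and $-1$ otherwise. These facts go back to~\cite{BuLi07, FaSj11, GLP13, DyZw16, DyGu16, Me21}, and we prove them in our generality in section~\ref{s:spectral}. We write
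$$Z_{V,\nabla}(z)=Z^*_{V,\nabla}\,z^{m}(1+\mathcal O(z)),\qquad Z^*_{V,\nabla}\in\IC^*,\quad m\in\IZ.$$

For a finite dimensional complex $(C,d)$, the line $\det C=\bigotimes_k(\Lambda^{\max}C^k)^{(-1)^k}$ is canonically isomorphic to $\det H(C,d)$. Let $h$ be an exact differential of degree $-1$ on $C$. Choose a volume element $\sigma_k$ of a complement of $\Ker h$ in $C^k$. The element $\bigotimes_k(h\sigma_{k+1}\wedge\sigma_k)^{(-1)^k}$ does not depend on these choices, and we call $\tau(C,d,h)$ its image in $\det H(C,d)$.

\begin{def1}
The \emph{dynamical torsion} is $\tdyn(V,\nabla)=Z^*_{V,\nabla}\cdot\tau\big(C^\bullet_{V,\nabla}(0),d,\iota_V\big)$.
\end{def1}

For Anosov flows this is, up to sign, the Fried section of Bismut and Shen~\cite{BiSh24}, which extends the dynamical torsion defined in~\cite{ChDa24} for contact flows.

\subsection{Realization of the Turaev torsion via resonant states}
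A nonsingular vector field also determines the Turaev torsion $\ttop(V,\nabla)\in\det\HH$, up to sign. It is a combinatorial invariant which depends on $V$ only through its homotopy class. Its definition is recalled in appendix~\ref{a:top}. Our main result reads:

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\begin{theo}\label{t:main}
Let $V$ be a nonsingular vector field satisfying \eqref{H}, for instance an Anosov vector field, and let $(\E,\nabla)$ be any flat vector bundle. Then $\pi_0:\Omega\to C^\bullet_{V,\nabla}(0)$ induces an isomorphism in cohomology and, under this isomorphism,
$$\tdyn(V,\nabla)=\pm\,\ttop(V,\nabla).$$
\end{theo}
\end{minipage}}
\medskip

For Anosov flows and for $\mathcal C^1$-linearizable Morse-Smale flows, the first assertion is the main theorem of~\cite{DaRi17}. Meddane extended it to Axiom A flows with strong transversality~\cite{Me21}. The new part is the identity between the torsions. In~\cite{DaRi17}, resonances are related to the torsion only for nonsingular Morse-Smale flows, unitary connections and $C=0$.

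For Anosov flows, earlier results are of two kinds. The first kind are invariance theorems. Dang, Guillarmou, Rivi\`ere and Shen showed that $Z_{V,\nabla}(0)$ is locally constant in $V$ as long as $C=0$~\cite{DGRS20}. This restriction was removed in~\cite{ChDa24, BiSh24} by passing to $\tdyn$. For contact flows, Chaubet and Dang also proved that the ratio of $\tdyn$ to a Turaev torsion is locally constant on the space of acyclic representations. Such theorems leave one unknown constant on each connected component. The second kind are evaluations in special geometries. They cover locally symmetric spaces~\cite{F86a, MoSt91, Sh18}, and acyclic bundles in dimension $3$ under various further assumptions~\cite{SM96, DGRS20, JeZu24, HuTa26}. Theorem~\ref{t:main} requires no Anosov deformation to a known example and no deformation of the bundle.

\subsection{The Fried conjecture}
Suppose that $\E$ is unimodular, which means that $\det\E$ has a flat Hermitian metric. Then $\det\HH$ carries the Reidemeister metric, which is characterized by $\|\ttop\|=1$. Bismut and Shen proposed the following statement as the correct form of Fried's conjecture~\cite{BiSh24}.

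\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\begin{coro}[Modified Fried conjecture]
For every Anosov flow on a closed manifold and every unimodular flat vector bundle, the Fried section $\tdyn(V,\nabla)$ has Reidemeister norm $1$.
\end{coro}
\end{minipage}}
\medskip

When there is no resonant state at $0$, we get Fried's original formula, together with its phase up to sign.

\begin{coro}
Suppose that \eqref{H} holds and that $C^\bullet_{V,\nabla}(0)=0$. Then $\E$ is acyclic and $Z_{V,\nabla}(0)=\pm\ttop(V,\nabla)$.
\end{coro}

By~\cite{BeLa26}, the assumption $C=0$ cannot be weakened to acyclicity.

\begin{rema}
The following example illustrates the normalizations. Let $V$ be an Anosov Reeb field for a contact form $\alpha$ on a closed connected $3$-manifold, and let $\E=M\times\IC$. By~\cite{DyZw17}, $C\cap\Ker\iota_V$ has a basis made of $1$, $d\alpha$ and closed currents $u_i$ of degree $1$, which we may take cohomologous to smooth forms $\omega_i$ giving a basis of $H^1(M,\IZ)$. Theorem~\ref{t:main} becomes
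$$Z^*_{V,\nabla}=\pm\frac{\int_M\alpha\wedge d\alpha}{|\operatorname{Tors}H_1(M,\IZ)|\,\det\left(\int_M\alpha\wedge u_i\wedge\omega_j\right)}.$$
For the geodesic flow of a hyperbolic surface of genus $g$, the three factors are $4\pi^2(2g-2)$, $2g-2$ and $(2\pi)^{2g}$. This agrees with Fried's value $\pm(2\pi)^{2-2g}$~\cite{F86b}.
\end{rema}

\subsection{Axiom A flows}
Let now $V$ be an Axiom A vector field without cycles on a closed manifold. Zeros are allowed, and no transversality is assumed. One can write $M$ as a composition of cobordisms $M_1,\ldots,M_r$ whose boundaries are transverse to $V$, in such a way that the complete orbits of each $M_i$ form one basic set~\cite{PuSh70}. The long exact sequences give $\det\HH=\bigotimes_i\det\HH^\bullet(M_i,\partial_-M_i;\E)$.

If the basic set is not a point, then \eqref{H} holds on $M_i$, and the corresponding factor contains the element $\tdyn(V|_{M_i},\nabla)$. If it is a zero $p$, the currents $[W^u(p)]\otimes e$ with $e\in\E_p$ identify the cohomology of $(M_i,\partial_-M_i)$ with $\E_p$, placed in degree $\dim W^s(p)$. Taking the tensor product, we obtain an isomorphism
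$$\tdyn(V,\nabla):\mathbb L_V=\bigotimes_{V(p)=0}(\det\E_p)^{(-1)^{\dim W^s(p)}}\longrightarrow\det\HH.$$
In the presence of zeros, the Turaev torsion is an isomorphism between the same two lines.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\begin{theo}\label{t:axiomA}
For every Axiom A flow without cycles on a closed manifold and every flat vector bundle, one has $\tdyn(V,\nabla)=\pm\ttop(V,\nabla)$.
\end{theo}
\end{minipage}}
\medskip

For Morse-Smale flows, this corresponds to the results of Fried~\cite{F87} and of Shen and Yu~\cite{ShYu21}. Unlike Theorem~\ref{t:main}, this statement involves the resonant states of each piece $M_i$ rather than a global resonant complex.

\subsection{Method and conventions}
We conjugate $d$ by an operator supported in a few flow boxes. It is chosen so that the transport equation smooths its solutions each time they cross the middle of a box. The dynamical determinants then become ordinary Fredholm determinants, and we show in sections~\ref{s:spectral} and~\ref{s:torsion} that the torsion does not change. The new expression makes sense for \emph{every} nonsingular vector field, and it is a homotopy invariant (section~\ref{s:homotopy}). We can therefore leave the class of hyperbolic flows and deform $V$ into a Morse-Smale field by a theorem of Asimov (section~\ref{s:proofs}). The idea of viewing Fried's conjecture as an independence of gauge appears in~\cite{HKS20}.

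From now on, all identities and limits in determinant lines are understood up to sign. We do not try to fix the sign by means of a homology orientation. We omit $\nabla$ from the notation.

\section{Spectral theory on transverse discs}\label{s:spectral}

In this section, $V$ is nonsingular and $\Lie$ acts on the sections of $\Lambda^kV^\perp\otimes\E$ or of $\Lambda^kT^*M\otimes\E$. Smooth sections always vanish to infinite order on $\partial_-M$.

\subsection{Escape function}
The next lemma is a variant of Lewowicz's quadratic forms~\cite{Le80}. It plays the role of the escape function of~\cite{FaSj11}.

\begin{lemm}\label{l:escape}
Under \eqref{H}, there is a smooth function $Q$ on $V^\perp$, polynomial and homogeneous of some even degree $\nu$ in the fibers, such that $\frac{d}{dt}Q(\Phi^t\xi)\geq|\Phi^t\xi|^\nu$.
\end{lemm}

\begin{proof}
Make the flow complete by attaching half-cylinders to $\partial M$, and extend the norm of $V^\perp$ so that it grows exponentially along them. Every nonzero covector now has an unbounded orbit. By compactness, there are $T,t_0>0$ such that, for each unit covector $\xi$ over $M$, one has $|\Phi^t\xi|\geq2$ on a subinterval of $[-T,T]$ of length $t_0$. Set
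$$Q(\xi)=\int_{-T}^T\operatorname{sgn}(t)(T-|t|)\,|\Phi^t\xi|^\nu dt.$$
Its derivative along the flow is $\int_{-T}^T|\Phi^t\xi|^\nu dt-2T|\xi|^\nu\geq(2^\nu t_0-2T)|\xi|^\nu$. It remains to take $\nu$ large.
\end{proof}

The cone $\Gamma=\{\xi\in V^\perp:Q(\xi)>0\}$ is forward invariant. We denote by $\DG$ the space of distributional sections whose wavefront set is contained in $\Gamma$. By the lemma, for $\xi\in V^\perp\setminus0$ with a backward orbit defined for all times,
\begin{equation}\label{e:past}
\Phi^t\xi\in\Gamma\ \text{ for all }t\leq0\quad\Longleftrightarrow\quad\Phi^t\xi\to0\ \text{ as }t\to-\infty.
\end{equation}

\subsection{Absorbing operators}
This paragraph does not use \eqref{H}. A \emph{box} is an embedding $(x,t)\mapsto\varphi^t(x)$ of $\overline D\times[-\epsilon,\epsilon]$ into the interior of $M$, where $D$ is a transverse disc identified with the unit ball of $\IR^{n-1}$. In a flat frame of $\E$, one has $\Lie=\partial_t$ on the box. A \emph{system} is a finite family of disjoint boxes, and $\Sigma$ denotes the union of their open discs. A \emph{core} is an open set $K\Subset\Sigma$ which meets every complete orbit.

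An \emph{$\eta$-chain} is a path which follows the flow and which, whenever it arrives on $\Sigma$, may jump by at most $\eta$ inside the same disc. We say that $(K,\eta)$ is \emph{admissible} if the $\eta$-chains which never arrive at a point of $K$ have bounded duration.

\begin{lemm}\label{l:systems}
If a closed set $Y$ contains no complete orbit, there is a system which is disjoint from $Y$ and has a core. For any core $K$, the pair $(K,\eta)$ is admissible for $\eta$ small enough.
\end{lemm}

\begin{proof}
By compactness, there are finitely many closed transverse discs outside $Y$ whose interiors meet all the complete orbits. We make them disjoint one at a time. Each point of the next disc can be pushed off the previous ones by flowing for a short time, together with a small subdisc around it. We replace this disc by finitely many such subdiscs, pushed by pairwise distinct times. By compactness again, slightly smaller discs form a core.

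Every orbit segment of some duration $T$ meets $K$, since otherwise a complete orbit would miss $K$. Suppose that there are $1/j$-chains of duration $T+2$ which never arrive in $K$. They have a bounded number of jumps, so a subsequence converges to an orbit segment. This segment crosses the open set $K$ at an interior time, which is a contradiction.
\end{proof}

On each box, fix smooth functions $\rho_-$ and $\rho_+$ of integral $1$, compactly supported in $(-\epsilon,0)$ and in $(0,\epsilon)$ respectively. Define
$$\rr_zu(x)=\int\rho_-(t)e^{zt}u(x,t)\,dt,\qquad\ee_zf(x,t)=\rho_+(t)e^{-zt}f(x),\qquad\widehat w_z=\ee_z\,w\,\rr_z,$$
and omit the index when $z=0$. Our operators $w$ on $\Sigma$ act on each disc separately, have a compactly supported kernel, and are continuous on $\mathcal C^\infty$ and on $L^2$. We write $\Psi^j$ for those which are pseudodifferential of order $j$. The meaning of $\widehat w$ is that a solution of $(\Lie+\widehat w)u=0$ which enters a box with the value $f$ leaves it with the value $(1-w)f$.

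Given an admissible pair $(K,\eta)$, we say that $w$ is \emph{absorbing} if the kernel of $1-w$ is supported in $\{(x,y):|x-y|\leq\eta,\ y\notin\overline K\}$. An example is a function $\chi\in\mathcal C_c^\infty(\Sigma,[0,1])$ equal to $1$ near $\overline K$.

\begin{lemm}\label{l:absorb}
Let $w$, $w'$ and $w_j$ be absorbing for the same admissible pair.
\begin{enumerate}
\item $\Lie+z+\widehat w_z$ is bijective on smooth sections, and its inverse $G_w=G_w(z)$ is bounded on $L^2$.
\item The operator $(w-w')\rr_zG_w\ee_z$ is nilpotent, and the kernels of its positive powers vanish near the diagonal.
\item If $w_j\to w$ strongly on $L^2$, with kernels in a fixed compact set, then $G_{w_j}\to G_w$ strongly.
\end{enumerate}
\end{lemm}

\begin{proof}
For $w=\chi$, the equation is solved on each orbit separately. If the orbit crosses $\Sigma$ at the points $x_i$ and at the times $t_i$, the fundamental solution with pole at time $t'$ is
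$$\mathbf 1_{t>t'}\,e^{-z(t-t')}\prod_i\left(1-\chi(x_i)\int_{t'}^{+\infty}\rho_-(r-t_i)\,dr\int_{-\infty}^t\rho_+(r-t_i)\,dr\right).$$
It vanishes once $[t',t]$ contains a whole box crossed in $K$. For the same reason the homogeneous equation has no nonzero solution. Thus
\begin{equation}\label{e:Gchi}
G_\chi(z)=\int_0^Ta(\cdot,t)\,e^{-tz}e^{-t\Lie}\,dt
\end{equation}
for some $T$ and some smooth function $a$. The \emph{return operator} $\mathcal T_z=\rr_zG_\chi\ee_z$ is given by the finite sum
\begin{equation}\label{e:return}
\mathcal T_zf(x)=\sum_{j\geq1}e^{-zt_j}\prod_{0<i<j}(1-\chi(x_i))\ H_j^*f(x),
\end{equation}
where $x_j=H_j(x)=\varphi^{-t_j}(x)$ are now the successive crossings in the past of $x$, and where the pullback includes parallel transport.

The kernel of $\chi-w$ is supported in $\{|x-y|\leq\eta,\ y\notin K\}$. Hence the kernel of $((\chi-w)\mathcal T_z)^j$ is supported on pairs joined by an $\eta$-chain which arrives at least $j$ times on $\Sigma$ and never in $K$. This operator is therefore zero for $j\geq j_0$, where $j_0$ does not depend on $w$, and
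$$G_w=G_\chi\sum_{j=0}^{j_0}\big(\ee_z(\chi-w)\rr_zG_\chi\big)^j.$$
This gives (1) and (3). It also shows that the powers of the operator in (2) have the same support property. A chain which joins a point to itself without arriving in $K$ could be repeated forever, so these supports miss the diagonal.
\end{proof}

\subsection{Dynamical determinants}
A \emph{test operator} is a product $F=\phi\psi$, where $\phi$ maps a finite dimensional space $B$ to smooth sections, and where $\psi$ takes values in $B$ and is given by integration against smooth sections compactly supported in the interior of $M$.

\begin{prop}\label{p:det}
Assume \eqref{H}. Fix a system, an admissible pair $(K,\eta)$ and a compact subset of $\Sigma\times\Sigma$ which supports the kernels of all the operators below. For $w\in\Psi^0$ and a test operator $F$, set $\ell=\Lie+z+\widehat w_z+F$. There are numbers $\Det(\ell)$, entire in $z$, with the following properties.
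\begin{enumerate}
\item[(a)] On $\DG$, the kernel and the cokernel of $\ell$ have the same finite dimension, and the cokernel is spanned by smooth sections. Moreover, $\ell$ is bijective if and only if $\Det(\ell)\neq0$.
\item[(b)] If $\ell$ is bijective, $S\in\Psi^{-\infty}$ has finite rank and $F'$ is a test operator, then
$$\Det(\ell+\widehat S_z+F')=\Det(\ell)\det\big(1+(\widehat S_z+F')\ell^{-1}\big).$$
\item[(c)] If $(w_j)$ is bounded in $\Psi^0$ and converges strongly to $w$, the corresponding determinants converge to $\Det(\ell)$.
\item[(d)] If $w=w_0+S$ with $w_0$ absorbing and $S\in\Psi^{-\infty}$, then $\Det(\ell)$ is the Fredholm determinant of $1+(\widehat S_z+F)G_{w_0}$ on $L^2$.
\item[(e)] Write $\Det_k$ when the bundle is $\Lambda^kV^\perp\otimes\E$, and let $P_\gamma$ be the linearized Poincar\'e map of $\gamma$. For $\operatorname{Re}z$ large,
\begin{equation}\label{e:trace}
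\Det_k(\Lie+z)=\exp\left(-\sum_\gamma\sum_{j\geq1}\frac{e^{-jz\mathcal P_\gamma}}{j}\,\frac{\Tr(M_\gamma^j)\Tr(\Lambda^kP_\gamma^{-j})}{|\det(1-P_\gamma^{-j})|}\right).
\end{equation}
\end{enumerate}
\end{prop}

The proof splits a transfer operator into a triangular part and a trace class part. This device is due to Baladi and Tsujii~\cite{BaTs08}. We give the details because property (c) is essential for us.

\begin{proof}
\emph{Step 1: reduction to $\Sigma$.} Fix $\chi$ as above, and write $G=G_\chi(z)$ and $F=\phi\psi$. Identify $T^*\Sigma$ with $V^\perp|_\Sigma$. Let $\mathcal H$ be the direct sum of the space of compactly supported distributions on $\Sigma$ with wavefront set in $\Gamma$, and of $B$. Since $\Gamma$ is forward invariant, \eqref{e:Gchi} shows that $G$ preserves $\DG$, where it still inverts $\Lie+z+\widehat\chi_z$. In view of the supports of $\rho_\pm$, we also have maps
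$$\rr'=\big((\chi-w)\rr_z,-\psi\big):\DG\to\mathcal H,\qquad\ee'=\ee_z\oplus\phi:\mathcal H\to\DG,$$
and $\ell=(1-\ee'\rr'G)G^{-1}$. Set $A=\rr'G\ee'$. Its block on $\Sigma$ is $(\chi-w)\mathcal T_z$, and its other blocks have smooth kernels. For linear maps $x$ and $y$, the operators $1-xy$ and $1-yx$ have kernels and cokernels which are isomorphic through $x$ and $y$. So it is enough to study $1-A$ on $\mathcal H$.

\emph{Step 2: Fourier series.} The times $t_j$ in \eqref{e:return} lie in a compact subset of $(0,+\infty)$. By Lemma~\ref{l:escape}, there is $c>0$ such that
\begin{equation}\label{e:gain}
Q(\xi)-Q(\xi')\geq3c\,(|\xi|^\nu+|\xi'|^\nu)
\end{equation}
for all the pairs $(\xi,\xi')=(\Phi^{t_j}\xi',\xi')$ in the wavefront relation of $A$. Choose real functions $\theta_i\in\mathcal C_c^\infty(\Sigma)$ with $\sum\theta_i^2=1$ near the supports of $\chi$ and of the operators $w$. We take their supports so small that $|Q(x,\xi)-Q(y_i,\xi)|\leq\frac c4|\xi|^\nu$ on $\operatorname{supp}\theta_i$, for some point $y_i$.

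Let $Jf$ be the family of Fourier coefficients of the $\theta_if$ on $(\IR/2\pi\IZ)^{n-1}$. It is indexed by $\lambda=(i,\xi)$ with $\xi\in\IZ^{n-1}$, and we set $|\lambda|=\max(1,|\xi|)$ and $Q(\lambda)=Q(y_i,\xi)$. The component in $B$ is treated as one more index, with $\xi=0$. We have $J^*JA=A$, and the matrix $\bA=JAJ^*$ is bounded on $l^2$. By \eqref{e:gain} and nonstationary phase, its entries are $\mathcal O((|\lambda|+|\mu|)^{-\infty})$ outside
$$\mathcal Z=\left\{(\lambda,\mu):Q(\lambda)-Q(\mu)\geq c\,(|\lambda|^\nu+|\mu|^\nu)\right\}.$$
Hence $\bA=\bT+\bS$, where $\bT=\mathbf 1_{\mathcal Z}\bA$ is bounded on $l^2$ and $\bS$ has rapidly decaying entries. All these bounds are uniform for $z$ bounded and $w$ bounded in $\Psi^0$.

Let $\mathcal X$ be the space of polynomially bounded sequences which decay rapidly on $\{Q(\lambda)\leq\frac c2|\lambda|^\nu\}$. Then $J^*\mathcal X\subset\mathcal H$ by the choice of the $\theta_i$, and $JA\mathcal H\subset\mathcal X$ by \eqref{e:gain}. So it is enough to study $1-\bA$ on $\mathcal X$.

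\emph{Step 3: the triangular part.} The relation $\mathcal Z$ is transitive. If $(\lambda,\mu')$ and $(\mu',\mu)$ belong to $\mathcal Z$, then $|\mu'|\lesssim|\lambda|+|\mu|$. Moreover, each step in $\mathcal Z$ increases $\int_0^{Q}(1+|r|)^{-1}dr$ by at least a fixed positive amount. Therefore $(\bT^j)_{\lambda\mu}=0$ unless $j\lesssim\log(2|\lambda||\mu|)$. It follows that each entry of $\bU=\sum_{j\geq0}\bT^j$ is a polynomial in finitely many entries of $\bT$. Using $|(\bT^j)_{\lambda\mu}|\leq\|\bT\|^j$, we also get $|\bU_{\lambda\mu}|\lesssim(|\lambda||\mu|)^{N_0}$ for some $N_0$.

A polynomially bounded matrix supported in $\mathcal Z$ acts on $\mathcal X$, with absolutely convergent sums. Indeed, let $f\in\mathcal X$ and $(\lambda,\mu)\in\mathcal Z$. If $Q(\mu)\leq0$ then $f_\mu$ decays rapidly, and if $Q(\mu)>0$ then $|\mu|\lesssim|\lambda|$. This gives convergence and a polynomial bound. If $Q(\lambda)\leq\frac c2|\lambda|^\nu$, then $Q(\mu)\leq-\frac c2|\lambda|^\nu$, so that $f_\mu$ decays rapidly and $|\lambda|\lesssim|\mu|$. This gives the required decay in $\lambda$. We conclude that $\bU$ inverts $1-\bT$ on $\mathcal X$, and
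$$1-\bA=(1-\bS\bU)(1-\bT).$$

\emph{Step 4: the determinant.} The entries of $\bS\bU$ are $\mathcal O(|\lambda|^{-\infty}|\mu|^{N_0})$. This matrix is thus of trace class on $l^2_N=\{f:|\lambda|^Nf\in l^2\}$ for $N$ large, and we define
$$\Det(\ell)=\det(1-\bS\bU).$$
This is an entire function of $z$. Since $\bS\bU$ maps both $\mathcal X$ and $l^2_N$ to rapidly decaying sequences, $1-\bS\bU$ has the same kernel and cokernel on these three spaces. This proves (a). In the situation of (c), the entries of $\bT$, $\bS$ and $\bU$ converge with uniform bounds. Hence $\bS\bU$ converges in trace norm, which proves (c).

We may transfer from $\bS$ to $\bT$ any rapidly decaying matrix $\bS_1$ supported in $\mathcal Z$. Indeed, this divides the determinant by $\det(1-\bS_1\bU)$, which equals $1$ because the finite sections of $\bS_1\bU$ are strictly triangular. In the situation of (b), enlarge $B$ so that $\widehat S_z+F'=\ee'\rr''$ with $\rr''$ of finite rank. Then $A$ is replaced by $A-\rr''G\ee'$, and we may keep the same $\bT$. The determinant is multiplied by
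$$\det\big(1+\rr''G\ee'(1-A)^{-1}\big)=\det(1+\rr''\ell^{-1}\ee'),$$
which proves (b).

\emph{Step 5: traces.} Take $F=0$. As $z\to+\infty$, the weights in \eqref{e:return} tend to $0$ in $\mathcal C^\infty$. Hence $\bT\to0$ in norm and $\bS\to0$ in trace norm on $l^2$. Since $\bT^j$ has zero diagonal, we get for large real $z$
$$\log\Det(\ell)=-\sum_{j\geq1}\frac1j\Tr(\bA^j-\bT^j)=-\sum_{j\geq1}\frac1j\sum_\lambda\Tr(JA^jJ^*)_{\lambda\lambda}.$$
In particular $\ell$ is bijective there. By (b) and analytic continuation, $\Det$ does not depend on the factorization of a test operator. By Poisson summation, the last sum over $\lambda$ is the flat trace of $A^j$, that is, the integral of its kernel over the diagonal.

If $w$ is absorbing, these flat traces vanish by Lemma~\ref{l:absorb}(2), and $\Det(\ell)=1$ for all $z$. Property (d) then follows from (b) when $S$ has finite rank, and from (c) in general.

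If $w=0$, then $A=\chi\mathcal T_z$. By \eqref{H}, the closed orbits are hyperbolic. The flat traces are thus given by the usual sums over fixed points, and we obtain \eqref{e:trace} except possibly for the coefficient $1/j$. To find this coefficient, let $x_1,\ldots,x_r$ be the crossings of $\gamma$. Let $\sigma$ be the cyclic shift of $\IC^r$ with one entry $1$ replaced by a variable $y$, and view $\chi$ as $\operatorname{diag}(\chi(x_i))$. By \eqref{e:return}, we need the coefficient of $y^j$ in
$$-\log\det\left(1-\chi\sigma\big(1-(1-\chi)\sigma\big)^{-1}\right)=-\log\frac{1-y}{1-y\prod_i(1-\chi(x_i))}.$$
The product vanishes because $\gamma$ meets $K$, so the coefficient is $1/j$. For $k=0$ and the trivial bundle all the terms are positive, which shows that the number of closed orbits grows at most exponentially. The series therefore converge absolutely for $\operatorname{Re}z$ large, and (e) follows.
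\end{proof}

The sign of $\det(1-P_\gamma^{-j})$ is $(-1)^{s_\gamma}\varepsilon_\gamma^j$. Hence \eqref{e:trace} gives
\begin{equation}\label{e:zeta}
Z_{V}(z)=\prod_k\Det_k(\Lie+z)^{(-1)^k}.
\end{equation}

\subsection{Pollicott-Ruelle resonances}\label{ss:res}
Take $w=0$ and $F=0$ in the previous proof. The inverse of $\Lie+z$ on $\DG$ is $G+G\ee_z(1-A)^{-1}\chi\rr_zG$, where
$$(1-A)^{-1}=1+J^*\left(\bU+\bU(1-\bS\bU)^{-1}\bS\bU\right)JA.$$
For large real $z$, the matrix $\bU$ is bounded on $l^2$. The inverse then maps smooth sections to $L^2$, so it coincides with $R(z)$ on them. Our estimates are locally uniform in $z$, and $(1-\bS\bU)^{-1}$ is meromorphic. Hence $R(z)u$ is a meromorphic family of currents for every $u\in\DG$, with Laurent coefficients in $\DG$.

Write $R(z)=\sum_{j\geq-m_0}z^jR_j$ near $0$, with $m_0\geq1$. The operators $R_j$ commute with $\Lie$ and satisfy $\Lie R_j+R_{j-1}=\delta_{j0}$. It follows that $\pi_0=R_{-1}$ is the projector onto $\Ker\Lie^{m_0}$ along the range of $\Lie^{m_0}$. On this range, $\Lie$ is bijective and $R(z)$ is holomorphic at $0$. Both subspaces are preserved by $d$ and $\iota_V$. As $V$ has no zero, $\iota_V$ is exact on $\DG$, and hence on each of them. Finally, Proposition~\ref{p:det}(a) gives $\DG=\Omega+\Lie\DG$, and so $\DG=\Omega+\Lie^{m_0}\DG$. Therefore $C=\pi_0\Omega=\Ker\Lie^{m_0}$, which is finite dimensional.

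\section{Torsion of infinite dimensional complexes}\label{s:torsion}

\subsection{Torsion associated with a determinant}
Let $(\CC,d)$ be a bounded complex of vector spaces and let $\iota$ be an exact differential of degree $-1$. Set $\A=\Ker\iota$ and $\ell=\iota d:\A\to\A$. We assume that $\ell$ has a bijective perturbation of finite rank. All perturbations preserve the degree. A \emph{determinant} for $\ell$ assigns numbers $\Det_k(\ell')\in\IC^*$ to each such perturbation $\ell'$, in such a way that
$$\Det_k(\ell'')=\Det_k(\ell')\det\big(\ell''\ell'^{-1}|_{\A^k}\big).$$
It is determined by its value at one $\ell'$. We set $\SDet=\prod_k\Det_k^{(-1)^k}$.

Choose $\ell'$, and a graded subspace $\A_1\subset\A$ of finite codimension on which $\ell'=\ell$. Then $h=\ell'^{-1}\iota$ is an exact differential with kernel $\A$, and $hd=1$ on $\A_1$. The subspace $\K=\A_1\oplus d\A_1$ has finite codimension and is preserved by $d$ and $h$. On it, $dh+hd=1$. Hence $\CC/\K$ has the same cohomology as $\CC$, and $h$ is exact on it. We define
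\begin{equation}\label{e:deftau}
\tau(\CC,d)=\SDet(\ell')\cdot\tau(\CC/\K,d,h)\in\det H(\CC,d).
\end{equation}

\begin{lemm}\label{l:algebra}
\begin{enumerate}
\item The element \eqref{e:deftau} does not depend on $\ell'$ and $\A_1$.
\item Let $g=1+b$, where $b$ has degree $0$ and finite rank, and $b^2=0$. Use the same determinant for $d$ and for $g^{-1}dg$. Then $g$ maps $\tau(\CC,g^{-1}dg)$ to $\tau(\CC,d)$.
\item Let $0\to\CC'\to\CC\to\CC''\to0$ be an exact sequence compatible with $d$ and $\iota$. Suppose that some $\ell'$ induces bijections of $\A'$ and $\A''$, and that $\SDet(\ell')$ is the product of their determinants. Then $\tau(\CC,d)=\tau(\CC',d)\otimes\tau(\CC'',d)$.
\end{enumerate}
\end{lemm}

\begin{proof}
In finite dimension, $\tau(C,d,h)$ is multiplicative in short exact sequences, and it equals $1$ when $dh+hd=1$. It is multiplied by $\prod_k(\det a_k)^{(-1)^k}$ when $h$ is composed with an automorphism $a$ of $\Ker h$.

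The first two facts show that we may shrink $\A_1$. Two perturbations $\ell'$ and $\ell''$ may thus be used with the same $\A_1$. The third fact, with $a=\ell''^{-1}\ell'$, then gives (1).

For (2), take $\A_1$ so small that $b$ vanishes on $\K$. The two differentials agree on $\A_1$, so we can use the same $\ell'$, $\K$ and $h$ for both. The map induced by $g$ on $\CC/\K$ is unipotent, and it acts trivially on $\det(\CC/\K)$.

For (3), use $\A_1\cap\A'$ in $\CC'$ and the image of $\A_1$ in $\CC''$. The three subcomplexes $\K$ form an exact sequence, and so do the three quotients.
\end{proof}

\subsection{Filters}
We return to forms on $M$, with $\iota=\iota_V$. Fix a system of boxes and a $1$-form $\alpha$ such that $\alpha(V)=1$ and $\alpha=dt$ on the boxes. Let $\pp u=\iota_V(\alpha\wedge u)$ be the projection onto $\A$. For $\kappa\in\Psi^{-1}$ acting on the $\E$-valued forms of $\Sigma$ and lowering the degree by one, set
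$$g_\kappa=1-dt\wedge\widehat\kappa\,\pp,\qquad d_\kappa=g_\kappa^{-1}\,d\,g_\kappa.$$
One has $g_\kappa g_{\kappa'}=g_{\kappa+\kappa'}$. For $u\in\A$, we compute in a box
$$d_\kappa u=d_xu+dt\wedge\left(\partial_tu+d_x\widehat\kappa u+\widehat\kappa\,d_xu\right).$$
Thus the operator associated with $d_\kappa$ is
$$\ell_\kappa=\Lie+\widehat{[d,\kappa]},\qquad[d,\kappa]=d\kappa+\kappa d\in\Psi^0.$$

\begin{def1}
We say that $\kappa$ is a \emph{filter} if $[d,\kappa]=w_0+S$, where $S\in\Psi^{-\infty}$ and where $w_0$ is absorbing for some admissible pair.
\end{def1}

Filters exist on every system which has a core. Indeed, let $\kappa_0$ be the operator $d^*\Delta^{-1}$ of $\IR^{n-1}$ with its kernel cut off near the diagonal, so that $[d,\kappa_0]-1$ is smoothing. Then $\kappa=\kappa_0\chi$ is a filter, with $w_0=\chi-\kappa_0\circ(d\chi\wedge)$.

For a filter and a test operator $F$ we set, without assuming \eqref{H},
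\begin{equation}\label{e:fredholm}
\Det_k(\ell_\kappa+F)=\det\left(1+(\widehat S+F)G_{w_0}\right)\quad\text{on }L^2(M,\Lambda^kV^\perp\otimes\E).
\end{equation}
Since $(\widehat S+F)G_{w_0}$ is of trace class and has smooth range, $\ell_\kappa+F$ has index zero on smooth sections. It is bijective exactly when \eqref{e:fredholm} is nonzero.

The number \eqref{e:fredholm} does not depend on $w_0$. If two choices are absorbing for the same pair, this follows from Lemma~\ref{l:absorb}(2), because $\det(1+N)=1$ for a nilpotent operator $N$ of trace class. In general, let $K$ and $K'$ be the two cores. The kernel of $1-[d,\kappa]$ is smooth off the diagonal, and also for $y$ near $\overline K\cup\overline{K'}$. Cutting it off produces a third choice which is absorbing for both pairs. In the same way, one can always decrease $\eta$.

We now have two kinds of complexes with a determinant. In each case we transport the torsion \eqref{e:deftau} to the cohomology of $d$ by means of $g_\kappa$.
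\begin{enumerate}
\item[(I)] If \eqref{H} holds and $\kappa$ is arbitrary, we use $(\DG,d_\kappa)$ and the determinant of Proposition~\ref{p:det} at $z=0$. The torsion is denoted by $\tau^\flat(\kappa)$.
\item[(II)] If $V$ is any nonsingular field and $\kappa$ is a filter, we use $(\Omega,d_\kappa)$ and \eqref{e:fredholm}. The torsion is denoted by $\tfil(V,\kappa)$.
\end{enumerate}

\subsection{A finite dimensional model}\label{ss:model}
Consider a complex of either kind. Let $Y$ be a finite union of disjoint boxes which includes those of the system. We claim that $\ell_\kappa+F$ is bijective for some test operator $F=\phi\psi$ \emph{supported away from $Y$}, meaning that the sections defining $\phi$ and $\psi$ vanish near $Y$.

On a slightly enlarged box, the equation $\ell_\kappa u=f$ has a unique solution with zero initial value, because the support of $\rho_-$ precedes that of $\rho_+$. Uniqueness shows that an element of $\Ker\ell_\kappa$ which vanishes outside $Y$ is zero. Existence, followed by a cutoff, shows that every smooth section is congruent modulo the range of $\ell_\kappa$ to one which vanishes near $Y$. We can thus choose $\psi$ bijective from $\Ker\ell_\kappa$ to $B$, and $\phi$ bijective from $B$ to a complement of the range. This proves the claim.

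Let $h=(\ell_\kappa+F)^{-1}\iota_V$ and $\A_1=\Ker\psi$. For $u$ of degree $k$, define
$$\Pi u=\big(\psi\,\pp(u-dhu),\ \psi hu\big)\in B^k\oplus B^{k-1}.$$
Here $\psi\pp d=\psi\pp d_\kappa$, and one checks directly that $\Ker\Pi=\K$. The map $\Pi$ intertwines $h$ with the shift $(y,y')\mapsto(y',0)$. Choose a right inverse $\sigma$ of $\psi$ with values in smooth sections vanishing near $Y$, and set
$$\varsigma(y,y')=\sigma y+\alpha\wedge\phi y'+d\sigma y'.$$
Then $h\varsigma(y,y')=\sigma y'$, so $\Pi\varsigma=1$. Thus $\Pi$ identifies $\CC/\K$ with $B^\bullet\oplus B^{\bullet-1}$, endowed with the differential $\Pi d\varsigma$.

Suppose that \eqref{H} holds and that $\kappa$ is a filter. By Proposition~\ref{p:det}(d), the same $F$ works for $\Omega$ and for $\DG$, so these two complexes have the same model. Hence $\Omega\subset\DG$ is a quasi-isomorphism. As $\Ker\pi_0$ is contracted by $\iota_V\Lie^{-1}$, \emph{this proves the first assertion of Theorem~\ref{t:main}}. In particular, all our torsions lie in $\det\HH$.

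The next lemma says that the torsion only depends on the determinants seen from outside $Y$, and that it does so continuously.

\begin{lemm}\label{l:limit}
Let $Y$ be a finite union of disjoint boxes of $V$. For $j\in\mathbb N\cup\{\infty\}$, let $V_j$ be equal to $V$ outside a compact subset of the interior of $Y$, with $dt(V_j)>0$ on $Y$. Consider a complex of kind (I) or (II) for $V_j$ whose boxes are among those of $Y$, with operator $\ell_j$ and torsion $\tau_j$. Suppose that
$$\Det_k(\ell_j+F)\longrightarrow\Det_k(\ell_\infty+F)$$
for every $k$ and every test operator $F$ supported away from $Y$. Then $\tau_j\to\tau_\infty$.
\end{lemm}

\begin{proof}
The orbits of $V_j$ cross each box of $Y$, so the above construction applies. Choose $F$ and $\varsigma$ for $j=\infty$. They also work for large $j$, and they give maps $\Pi_j$ with a common target. If $\phi'\psi'$ is a test operator of rank one supported away from $Y$, then
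$$\psi'(\ell_j+F)^{-1}\phi'=\frac{\Det_k(\ell_j+F+\phi'\psi')}{\Det_k(\ell_j+F)}-1$$
converges to its value at $j=\infty$. Hence $\Pi_ju\to\Pi_\infty u$ for every $u\in\Omega$ vanishing near $Y$. In particular, the differentials $\Pi_jd\varsigma$ converge.

By the Poincar\'e lemma, $\HH$ has a basis represented by closed forms $u$ which either vanish near $Y$ or have degree $0$. These forms are fixed by every $g_\kappa$, and $\Pi_ju=(\psi u,0)$ in degree $0$. So the cocycles $\Pi_ju$ converge, and for each $j$ they give a basis of the cohomology of the model. The torsion of a based finite dimensional complex with based cohomology is continuous under such limits. Since $\SDet(\ell_j+F)$ converges too, the lemma follows from \eqref{e:deftau}.
\end{proof}

\begin{coro}\label{c:smoothing}
The torsions $\tau^\flat(\kappa)$ and $\tfil(V,\kappa)$ do not change when an element of $\Psi^{-\infty}$ is added to $\kappa$.
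\end{coro}

\begin{proof}
For an element of finite rank, this is Lemma~\ref{l:algebra}(2). In general, approximate its kernel in $\mathcal C^\infty$ by kernels of finite rank. The determinants converge by Proposition~\ref{p:det}(c) or by \eqref{e:fredholm}, and Lemma~\ref{l:limit} applies.
\end{proof}

\subsection{From resonant states to filters}
Let $\Theta_j$ be the convolution on $\IR^{n-1}$ by a compactly supported mollifier at scale $1/j$. It commutes with $d$. For $j$ large, $\kappa\Theta_j$ belongs to $\Psi^{-\infty}$. The operators $[d,\kappa\Theta_j]=[d,\kappa]\Theta_j$ are bounded in $\Psi^0$ and converge strongly to $[d,\kappa]$.

\begin{prop}\label{p:dynfil}
Under \eqref{H}, one has $\tdyn(V)=\tfil(V,\kappa)$ for every filter $\kappa$. Moreover, $\Det_k(\Lie+z)$ vanishes at $z=0$ to the order $m_k=\dim(C^k\cap\Ker\iota_V)$.
\end{prop}

\begin{proof}
We first compute $\tau^\flat(0)$ with $\ell'=\Lie+\pi_0$ and $\A_1=\A\cap\Ker\pi_0$. By paragraph~\ref{ss:res}, $\K=\Ker\pi_0$ and the quotient is $C$. There $h=(1+\Lie)^{-1}\iota_V$, and $1+\Lie$ is unipotent. Therefore
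$$\tau^\flat(0)=\SDet(\Lie+\pi_0)\,\tau(C,d,\iota_V).$$
Let $F$ be a test operator such that $\Lie+F$ is bijective. For $z$ near $0$, by the definition of a determinant,
$$\Det_k(\Lie+z+\pi_0)=\frac{\Det_k(\Lie+z+F)}{\det\big(1+(F-\pi_0)(\Lie+z+\pi_0)^{-1}\big)}.$$
This is continuous at $z=0$, since $(\Lie+z+\pi_0)^{-1}=(\Lie+z+1)^{-1}\pi_0+R(z)(1-\pi_0)$. For $z\neq0$ it equals $(1+1/z)^{m_k}\Det_k(\Lie+z)$. This gives the order of vanishing. With \eqref{e:zeta}, it also gives $\SDet(\Lie+\pi_0)=Z_V^*$, so that $\tau^\flat(0)=\tdyn(V)$.

By Corollary~\ref{c:smoothing}, $\tau^\flat(\kappa\Theta_j)=\tau^\flat(0)$. By Proposition~\ref{p:det}(c) and (d), $\Det_k(\ell_{\kappa\Theta_j}+F)$ converges to \eqref{e:fredholm} for every test operator $F$. Lemma~\ref{l:limit} then shows that $\tau^\flat(\kappa\Theta_j)\to\tfil(V,\kappa)$.
\end{proof}

\section{Homotopy invariance}\label{s:homotopy}

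In this section, $V$ is an arbitrary nonsingular vector field. We shall use the following consequence of Lemma~\ref{l:absorb}(3): for $S$ and $F$ fixed, the right-hand side of \eqref{e:fredholm} is continuous under strong convergence of the absorbing operator.

\subsection{Independence of the filter}
We call a system \emph{thin} if every orbit segment of duration $1$ spends a time less than $1/2$ in its boxes. Any system becomes thin when its boxes are shortened enough.

\begin{prop}
The element $\tfil(V)=\tfil(V,\kappa)$ is the same for all filters on thin systems.
\end{prop}

\begin{proof}
Let $\kappa$ be a filter on a system, and let $\kappa'\in\Psi^{-1}$ act on further boxes, disjoint from the first ones. We claim that $\kappa\oplus\kappa'$ is a filter with the same torsion as $\kappa$. Decrease $\eta$ so that the pair $(K,\eta)$ used for $\kappa$ is admissible in the enlarged system. By Corollary~\ref{c:smoothing}, we may assume that the kernel of $\kappa'$ is supported in $|x-y|\leq\eta/2$. The operators $w_0\oplus[d,\kappa']\Theta_j$ are then absorbing for large $j$, and so is their strong limit $w_0\oplus[d,\kappa']$. Using them in \eqref{e:fredholm}, we deduce from Corollary~\ref{c:smoothing} and Lemma~\ref{l:limit} that
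$$\tfil(V,\kappa)=\tfil(V,\kappa\oplus\kappa'\Theta_j)\longrightarrow\tfil(V,\kappa\oplus\kappa').$$

Now let $\kappa_1$ and $\kappa_2$ be filters on two thin systems. The union of all their boxes contains no complete orbit. By Lemma~\ref{l:systems}, there is a filter $\kappa_3$ on a system disjoint from both. The claim gives $\tfil(V,\kappa_i)=\tfil(V,\kappa_i\oplus\kappa_3)=\tfil(V,\kappa_3)$ for $i=1,2$.
\end{proof}

\subsection{Deformation of the vector field}

\begin{prop}\label{p:homotopy}
If $(V_s)$ is a smooth path of nonsingular vector fields, then $\tfil(V_s)$ does not depend on $s$.
\end{prop}

\begin{proof}
Suppose first that $V_s=V_0$ outside a compact subset of the interior of a box $U$ of $V_0$. Choose a filter $\kappa$ on a system which is disjoint from $U$ and which is thin for all small $s$. Add $U$ to the system, and decrease $\eta$ so that $(K,\eta)$ remains admissible.

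For $s$ small, the orbits of $V_s$ cross $U$. An orbit entering at $x$ leaves at $H_s(x)$, where $H_s$ is a compactly supported diffeomorphism of the disc which moves points by less than $\eta/2$. Outside $U$, the chains of $V_s$ are therefore chains of $V_0$ for the enlarged system. In particular, $\kappa$ is also a filter for $V_s$. Cartan's homotopy formula for the isotopy $H_s$ gives an operator $\kappa_s$ of degree $-1$, with compactly supported kernel, such that
$$(H_s^{-1})^*=1-[d,\kappa_s].$$
Since $\kappa_s\Theta_j\in\Psi^{-\infty}$, we have $\tfil(V_0,\kappa\oplus\kappa_s\Theta_j)=\tfil(V_0)$.

We compute the determinants of $\kappa\oplus\kappa_s\Theta_j$ with the absorbing operators $w_0\oplus[d,\kappa_s]\Theta_j$. They converge to
$$\det\big(1+(\widehat S+F)G_{w_\infty}\big),\qquad w_\infty=w_0\oplus\big(1-(H_s^{-1})^*\big).$$
Let $G'$ be the inverse given by Lemma~\ref{l:absorb} for $V_s$ and $w_0$, and let $f$ be a smooth section vanishing near $U$. The sections $G_{w_\infty}f$ and $G'f$ solve the same equation outside $U$, and both are transmitted across $U$ by $(H_s^{-1})^*$. Changing the first one inside $U$ thus gives a solution of the second problem. By uniqueness they agree outside $U$. Hence, for $F$ supported away from the boxes, the limit above equals $\det(1+(\widehat S+F)G')$, which is the determinant attached to $(V_s,\kappa)$. Lemma~\ref{l:limit} yields $\tfil(V_0)=\tfil(V_s)$ for small $s$.

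Consider now a general path. The collars of $\partial M$ defined by the flows are isotopic. After conjugating by an isotopy of $M$, which acts trivially on $\HH$, we may assume that $V_s=V_0$ outside a compact subset of the interior. Take a finite partition of unity $(\beta_i)$ on this subset, each $\beta_i$ being supported in the interior of a box of $V_0$. For $(s_i)$ in a small cube, each $\beta_i$ is still supported in the interior of a box of $V_0+\sum\beta_i(V_{s_i}-V_0)$. By the first part, the torsion of this field is locally constant in each variable $s_i$, so it is constant on the cube. Thus $\tfil(V_s)$ is constant near $s=0$, and likewise near any other value of $s$.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{p:gluing}
Suppose that $M=M_1\cup M_2$ is a composition of cobordisms along a hypersurface $\partial_+M_1=\partial_-M_2$ transverse to $V$. Then $\tfil(V)=\tfil(V|_{M_1})\otimes\tfil(V|_{M_2})$.
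\end{prop}

\begin{proof}
Extension by zero and restriction give an exact sequence
$$0\to\Omega(M_2)\to\Omega(M)\to\Omega(M_1)\to0.$$
Choose filters $\kappa_i$ on $M_i$, with boxes so short that their union is thin. A chain crosses the hypersurface at most once, so $\kappa_1\oplus\kappa_2$ is a filter on $M$. For $F=F_1\oplus F_2$, all the operators in \eqref{e:fredholm} preserve the sections supported in $M_2$. They induce the corresponding operators of $M_2$ and $M_1$ on the subspace and on the quotient. The Fredholm determinant is therefore a product, and Lemma~\ref{l:algebra}(3) applies.
\end{proof}

\section{Comparison with the Turaev torsion}\label{s:proofs}

\subsection{A single closed orbit}

\begin{lemm}\label{l:orbit}
Let $W$ be nonsingular and let $f$ be a Morse-Bott function, constant on $\partial_-M$ and on $\partial_+M$. Suppose that the critical set of $f$ is a closed orbit $\gamma$ of $W$, and that $Wf<0$ outside $\gamma$. Then $\tfil(W)=\ttop(W)$.
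\end{lemm}

\begin{proof}
Identify $\gamma$ with $\IR/\IZ$ and assume $f(\gamma)=0$. A neighborhood of $\gamma$ is modelled on the sum of two flat Euclidean bundles, with $f=|x|^2-|y|^2$. Choose a metric which is locally a product there. Let $\partial_\theta$ be the horizontal vector field in the direction of $W$, and let $\beta$ be a cutoff in this neighborhood, equal to $1$ near $\gamma$. For $a>0$, set
$$V=-a\nabla f+\beta\,\partial_\theta,\qquad X=-a\nabla f+\beta\cos(2\pi\theta)\,\partial_\theta.$$
The segment from $W$ to $V$ consists of nonsingular fields. The only complete orbit of $V$ is the hyperbolic orbit $\gamma$, so $V$ satisfies \eqref{H}. By Propositions~\ref{p:dynfil} and~\ref{p:homotopy}, it is enough to prove that $\tdyn(V)=\ttop(V)$ for $a$ large.

Let $\E'$ be the tensor product of $\E|_\gamma$ with the orientation line of the stable bundle. Its monodromy is $M'=\varepsilon_\gamma M_\gamma$. Let $C_\gamma$ be the generalized kernel of $\nabla_{\partial_\theta}$ on $\Omega^\bullet(\gamma,\E')$. The unstable manifold $W^u$ of $\gamma$ has a projection $\varpi$ onto $\gamma$ which commutes with the flow. The map $v\mapsto\varpi^*v\wedge[W^u]$ is injective, it commutes with $d$ and with the contractions, and it takes values in $\DG$ by \eqref{e:past}. So it embeds $C_\gamma$ into $C$, with a shift of degree by $s_\gamma$. These are the resonant states described in~\cite[Sect.~5]{DaRi17}. In \eqref{e:trace}, we have
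\begin{equation}\label{e:strong}
\frac{\Tr(\Lambda^kP_\gamma^{-j})}{|\det(1-P_\gamma^{-j})|}=\delta_{k,s_\gamma}\,\varepsilon_\gamma^j+\mathcal O(e^{-2aj}).
\end{equation}
For $a$ large, $\Det_k(\Lie+z)$ is thus the product of $\det(1-e^{-z}M')^{\delta_{k,s_\gamma}}$ and of a function which is holomorphic and nonzero near $0$. By Proposition~\ref{p:dynfil}, $\dim C=\dim C_\gamma$, and the embedding is an isomorphism.

We compute $\ttop(V)$ with the gradient field $X$, which replaces $\gamma$ by two zeros as in~\cite{Fr82}. The zeros of the linear homotopy from $V$ to $X$ lie over the arc $[\frac14,\frac34]$ of $\gamma$. The stable manifolds of $X$ lie in $\{f\geq0\}$ and meet $W^u$ only along $\gamma$. Hence the integrals of $\varpi^*v\wedge[W^u]$ over them are the value of $v$ at $p=\frac34$ and the integral of $v$ over $\gamma\setminus\{p\}$. After transport along the arc, the Thom-Smale complex is
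$$\E'_p\xrightarrow{\ 1-M'\ }\E'_p,$$
with the same volume element in both degrees, and the integral is computed by transporting $v$ forward to $p$. Both torsions are therefore the power $(-1)^{s_\gamma}$ of the corresponding torsions of the circle $(\gamma,\E')$.

On the circle, we split $\E'$ into two summands. On the first one, $1-M'$ is invertible and both torsions equal $\det(1-M')$. On the second one, of rank $r$, there is a periodic frame in which $\nabla_{\partial_\theta}=\partial_\theta+N$ with $N$ constant and nilpotent. The zeta function is $(1-e^{-z})^r$, whose leading coefficient is $1$. The resonant states are the $v$ and $v\,d\theta$ with $v$ constant. The integration map is the identity in degree $0$, and it is the unipotent matrix $\int_0^1e^{-tN}dt$ in degree $1$. So the two volume elements agree.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
The first assertion was proved in paragraph~\ref{ss:model}.

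\subsubsection{The case $n\geq4$}
By Theorem~\ref{t:asimov}, $V$ is homotopic to a nonsingular Morse-Smale field $W$. Regular levels of its Lyapunov function cut $M$ into pieces to which Lemma~\ref{l:orbit} applies. Both $\tfil$ and $\ttop$ are homotopy invariant and multiplicative under gluing. With Proposition~\ref{p:dynfil}, we get
$$\tdyn(V)=\tfil(V)=\tfil(W)=\ttop(W)=\ttop(V).$$

\subsubsection{The case $n\leq3$}
For $q=1,2$, let $W_q$ be the Morse-Smale gradient field on $\IC P^q$ whose flow is $[z_i]\mapsto[z_i\exp(-i\cdot t)]$, where $i=0,\ldots,q$ is the index of the coordinate. Consider $V'=V+aW_q$ on $M\times\IC P^q$, with the pullback of $\E$. By transversality, a bounded cotangent orbit of $W_q$ is zero. Hence $V'$ satisfies \eqref{H}, and the theorem holds for $V'$.

The invariant submanifolds $\IC P^i=\{z_{i+1}=\cdots=z_q=0\}$ are attracting, and their conormal vectors tend to $0$ in the past. The union of the wavefront sets of the elements of $C$ is backward invariant and contained in $\Gamma$, so its covectors also tend to $0$ in the past by \eqref{e:past}. Applying \eqref{e:past} to $V'$, we see that the currents $u\otimes[\IC P^i]$ with $u\in C$ are resonant states of $V'$. This embeds $q+1$ copies of $C$, shifted by even degrees, into the resonant complex $C'$ of $V'$. The embedding commutes with $d$ and with the contractions.

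The closed orbits of $V'$ are the products of those of $V$ with the zeros of $W_q$, whose stable dimensions are $0,2,\ldots,2q$. Thus $Z_{V'}=Z_V^{q+1}$. As in \eqref{e:strong}, formula \eqref{e:trace} shows that for $a$ large the $k$-th determinant of $V'$ equals $\prod_{i=0}^q\Det_{k-2i}(\Lie+z)$, up to a factor which is holomorphic and nonzero near $0$. Hence $\dim C'=(q+1)\dim C$, and the embedding is onto. It follows that $\tdyn(V')=\tdyn(V)^{\otimes(q+1)}$ under the K\"unneth isomorphism.

To compute $\ttop(V')$, add $aW_q$ to the gradient field and to the homotopy used for $V$. The Thom-Smale complex and the zero set are replaced by $q+1$ copies of themselves, so $\ttop(V')=\ttop(V)^{\otimes(q+1)}$. The ratio $\tdyn(V)/\ttop(V)\in\IC^*/\{\pm1\}$ has therefore a trivial square and a trivial cube. It is thus trivial.\qed

\subsection{Proof of Theorem~\ref{t:axiomA}}
Since $\ttop$ is multiplicative, we may treat each piece $M_i$ separately. If its basic set is not a point, we apply Theorem~\ref{t:main}. If it is a hyperbolic zero $p$, then $V$ has a Morse Lyapunov function $f$ on $M_i$ whose only critical point is $p$, and we may take $Vf$ to have a negative definite Hessian at $p$. The linear homotopy from $V$ to $-\nabla f$ then vanishes only at $p$, in a nondegenerate way. The Thom-Smale complex is $\E_p$, and integration over the stable manifold sends $[W^u(p)]\otimes e$ to $\pm e$. So the two isomorphisms coincide.\qed

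\appendix

\section{A brief reminder on Turaev torsion and on Asimov's theorem}\label{a:top}

\subsection{Turaev torsion}
Let $V$ be transverse to $\partial M$, with nondegenerate zeros if it has any. Set $\operatorname{ind}_V(p)=\operatorname{sgn}\det dV(p)$ and $\mathbb L_V=\bigotimes_{V(p)=0}(\det\E_p)^{\operatorname{ind}_V(p)}$. Let $X$ be a Morse-Smale gradient field which enters and leaves $M$ along the same boundary components as $V$. Its Thom-Smale complex is $\bigoplus_{\dim W^s(p)=k}\E_p$ in degree $k$. Integration over the stable manifolds identifies its cohomology with $\HH$, whence $\mathbb L_X\simeq\det\HH$.

Take a generic homotopy from $V$ to $X$ through fields transverse to $\partial M$. Its zero set projects to a canonically oriented $1$-chain with boundary $\sum\operatorname{ind}_X(p)\,p-\sum\operatorname{ind}_V(p)\,p$. Parallel transport in $\det\E$ along this chain gives
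$$\ttop(V,\nabla):\mathbb L_V\simeq\mathbb L_X\simeq\det\HH.$$
Up to sign, this isomorphism does not depend on $X$ or on the homotopy~\cite{Tu90, FaTu00}. See~\cite{BuHa06} for this formulation. When $V$ is nonsingular, $\mathbb L_V=\IC$ and $\ttop$ is an element of $\det\HH$. It is the torsion of the Euler structure defined by $V$, and it is a homotopy invariant by construction. It is multiplicative under composition of cobordisms, as one sees by keeping $X$ and the homotopy transverse to the common hypersurface.

\subsection{Nonsingular Morse-Smale flows}
These are the flows of nonsingular vector fields whose nonwandering set consists of finitely many hyperbolic closed orbits, with transverse stable and unstable manifolds. Such a field $W$ has a Morse-Bott Lyapunov function $f$~\cite{Mey68, Mo79}. The critical set of $f$ is the union of the closed orbits, $f$ takes distinct values on them, and $Wf<0$ elsewhere. Moreover, $f$ is maximal on $\partial_-M$ and minimal on $\partial_+M$. We use the following result of~\cite{As75}. See also~\cite[Prop.~3.3]{Mi26} for its statement for pairs $(M,\partial_-M)$.

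\begin{theo}[Asimov]\label{t:asimov}
On a compact manifold of dimension $n\geq4$, every nonsingular vector field is homotopic, through nonsingular vector fields, to a nonsingular Morse-Smale vector field.
\end{theo}

\begin{thebibliography}{99}
\bibitem{As75} D.~Asimov, \emph{Homotopy of non-singular vector fields to structurally stable ones}, Ann. of Math. 102 (1975), 55--65
\bibitem{BaTs08} V.~Baladi, M.~Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. 469 (2008), 29--68
\bibitem{BeLa26} S.~Becker, B.~Lawton, \emph{Counterexamples to the ordinary Fried conjecture near hyperbolic metrics}, arXiv:2610.22281 (2026)
\bibitem{BiSh24} J.-M.~Bismut, S.~Shen, \emph{Anosov vector fields and Fried sections}, arXiv:2405.14583 (2024)
\bibitem{BuHa06} D.~Burghelea, S.~Haller, \emph{Euler structures, the variety of representations and the Milnor-Turaev torsion}, Geom. Topol. 10 (2006), 1185--1238
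\bibitem{BuLi07} O.~Butterley, C.~Liverani, \emph{Smooth Anosov flows: correlation spectra and stability}, J. Mod. Dyn. 1 (2007), 301--322
\bibitem{ChDa24} Y.~Chaubet, N.V.~Dang, \emph{Dynamical torsion for contact Anosov flows}, Anal. PDE 17 (2024), arXiv:1911.09931
\bibitem{DGRS20} N.V.~Dang, C.~Guillarmou, G.~Rivi\`ere, S.~Shen, \emph{The Fried conjecture in small dimensions}, Invent. Math. 220 (2020), 525--579
\bibitem{DaRi17} N.V.~Dang, G.~Rivi\`ere, \emph{Topology of Pollicott-Ruelle resonant states}, arXiv:1703.08037 (2017)
\bibitem{DyGu16} S.~Dyatlov, C.~Guillarmou, \emph{Pollicott-Ruelle resonances for open systems}, Ann. H. Poincar\'e 17 (2016), 3089--3146
\bibitem{DyZw16} S.~Dyatlov, M.~Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. ENS 49 (2016), 543--577
\bibitem{DyZw17} S.~Dyatlov, M.~Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. 210 (2017), 211--229
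\bibitem{FaTu00} M.~Farber, V.~Turaev, \emph{Poincar\'e-Reidemeister metric, Euler structures, and torsion}, J. Reine Angew. Math. 520 (2000), 195--225
\bibitem{FaSj11} F.~Faure, J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. 308 (2011), 325--364
\bibitem{Fr82} J.M.~Franks, \emph{Homology and dynamical systems}, CBMS Regional Conference Series 49, AMS (1982)
\bibitem{F86a} D.~Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. 84 (1986), 523--540
\bibitem{F86b} D.~Fried, \emph{Fuchsian groups and Reidemeister torsion}, Contemp. Math. 53 (1986), 141--163
\bibitem{F87} D.~Fried, \emph{Lefschetz formulas for flows}, Contemp. Math. 58, Part III (1987), 19--69
\bibitem{F95} D.~Fried, \emph{Meromorphic zeta functions for analytic flows}, Comm. Math. Phys. 174 (1995), 161--190
\bibitem{GLP13} P.~Giulietti, C.~Liverani, M.~Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. 178 (2013), 687--773
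\bibitem{HKS20} C.~Hadfield, S.~Kandel, M.~Schiavina, \emph{Ruelle zeta function from field theory}, Ann. H. Poincar\'e 21 (2020), 3835--3867
\bibitem{HuTa26} T.~Humbert, Z.~Tao, \emph{Generic twisted Pollicott-Ruelle resonances and zeta function at zero}, arXiv:2602.12166 (2026)
\bibitem{JeZu24} M.~J\'ez\'equel, J.~Zung, \emph{Zeta functions and the Fried conjecture for smooth pseudo-Anosov flows}, arXiv:2409.17014 (2024)
\bibitem{Le80} J.~Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations 38 (1980), 192--209
\bibitem{Me21} A.~Meddane, \emph{A Morse complex for Axiom A flows}, arXiv:2107.08875 (2021)
\bibitem{Mey68} K.R.~Meyer, \emph{Energy functions for Morse Smale systems}, Amer. J. Math. 90 (1968), 1031--1040
\bibitem{Mi26} S.~Miyoshi, \emph{Morse homology of nonsingular Morse-Smale foliations and its duality theorem}, arXiv:2611.04560 (2026)
\bibitem{Mo79} J.W.~Morgan, \emph{Non-singular Morse-Smale flows on 3-dimensional manifolds}, Topology 18 (1979), 41--53
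\bibitem{MoSt91} H.~Moscovici, R.~Stanton, \emph{R-torsion and zeta functions for locally symmetric manifolds}, Invent. Math. 105 (1991), 185--216
\bibitem{PuSh70} C.~Pugh, M.~Shub, \emph{The $\Omega$-stability theorem for flows}, Invent. Math. 11 (1970), 150--158
\bibitem{SM96} H.~S\'anchez-Morgado, \emph{R-torsion and zeta functions for analytic Anosov flows on 3-manifolds}, Trans. AMS 348 (1996), 963--973
\bibitem{Sh18} S.~Shen, \emph{Analytic torsion, dynamical zeta functions, and the Fried conjecture}, Anal. PDE 11 (2018), 1--74
\bibitem{ShYu21} S.~Shen, J.~Yu, \emph{Morse-Smale flow, Milnor metric, and dynamical zeta function}, J. \'Ec. polytech. Math. 8 (2021), 585--607
\bibitem{Tu90} V.~Turaev, \emph{Euler structures, nonsingular vector fields, and torsions of Reidemeister type}, Math. USSR Izv. 34 (1990), 627--662
\end{thebibliography}
\end{document}
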